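\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\tl}{\mathrm{tail}}
\newcommand{\hd}{\mathrm{head}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tdelta}{\tilde{\delta}}

\begin{document}

\title{A Nearly Cubic Algorithm for the Linear Arrow-Debreu Market}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes an exact equilibrium of a linear Arrow-Debreu market with $n$ agents and $m$ nonzero utilities, all integers of size at most $U$, in expected time $\tO(n^2\sqrt m\log U)$. The bound counts bit operations and is at most $\tO(n^3\log U)$. The previous bound, due to Duan, Garg, and Mehlhorn, is $O(n^7\log^3(nU))$. Merely writing down the prices can take $\Omega(n^2\log U)$ bits. An $\eps$-approximate equilibrium is found in time $\tO(m\log U+n\sqrt m\log(1/\eps))$, which is nearly linear for dense markets. The algorithm follows a central path whose Newton systems are close to Laplacians of Eulerian digraphs. It makes each step in time $\tO(n)$ and handles the long numbers by a recursion on the precision.
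\end{abstract}

\section{Introduction}

The exchange market goes back to Walras. Agents bring divisible goods to a market, sell them, and use the proceeds to buy the bundles that they like best. Prices are in equilibrium if supply then equals demand. We study the case of linear utility functions.

We show that an exact equilibrium can be computed with an expected number of
\[ \tO(n^2\sqrt m\,\log U)\;\le\;\tO(n^3\log U) \]
bit operations (Theorem~\ref{thm:main}). Here $n$ is the number of agents, $m$ is the number of nonzero utilities, $U\ge2$ bounds the utilities, and $\tO$ hides factors polylogarithmic in $n\log U$. Compared with the bound $O(n^7\log^3(nU))$ of Duan, Garg, and Mehlhorn~\cite{DGM}, we save a factor of about $n^4$, and of about $n^{4.5}$ for sparse markets. The dependence on $\log U$ becomes nearly linear.

The model is that of~\cite{DGM}. Agent $i$ owns the single unit of good $i$ and has utility $u_{ij}\in\{0,1,\ldots,U\}$ for the unit of good $j$. We write $b_i$ for agent $i$ as a buyer and $c_j$ for good $j$. An \emph{equilibrium} consists of positive prices $p_j$ and money flows $f_{ij}\ge0$ such that
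\begin{itemize}
\item $\sum_j f_{ij}=p_i$ for every buyer and $\sum_i f_{ij}=p_j$ for every good, and
\item $f_{ij}>0$ implies $u_{ij}/p_j=\max_l u_{il}/p_l$.
\end{itemize}
In an \emph{$\eps$-equilibrium}, the absolute errors in the $2n$ equations sum to at most $\eps\max_jp_j$, and $f_{ij}>0$ implies $u_{ij}/p_j\ge(1-\eps)\max_lu_{il}/p_l$. As in~\cite{DGM}, we assume that the digraph $\{(i,j):u_{ij}>0\}$ is strongly connected. Other markets that have an equilibrium are handled by solving their strong components separately and scaling the prices~\cite{Jain,DGV}. We also assume $n\ge2$, so that $n\le m\le n^2$.

Equilibria exist by the work of Arrow and Debreu~\cite{AD} and Gale~\cite{Gale}. Eaves~\cite{Eaves} wrote the equilibrium conditions as a linear complementarity problem; we use the same kind of variables. The first polynomial algorithms are due to Jain~\cite{Jain} and Ye~\cite{Ye}. Ye's interior point method needs $O(n^4\log(1/\eps))$ arithmetic operations. Even if one grants that $O(n\log(nU))$ bits of accuracy suffice for it, this amounts to about $n^6$ bit operations. Duan and Mehlhorn~\cite{DM} found a combinatorial algorithm, which was accelerated in~\cite{DGM} and extended to general endowments in~\cite{CM}. Garg and V\'egh~\cite{GV} gave a strongly polynomial algorithm with $O(n^9m\log^2n)$ arithmetic operations.

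Much faster methods are known for approximating equilibria of Fisher markets, where the budgets are fixed. These equilibria solve convex flow problems. Hence the almost-linear time algorithm of Chen et al.~\cite{CKLPPS} applies, and so does the recent method of Jiang, Li, Sidford, and Zhang~\cite{JLSZ}, whose running time has the same factor $n\sqrt m$ as ours. These methods rest on symmetric structure. In an exchange market, a price is also somebody's budget, and this feedback is not symmetric. Exact solutions pose a second difficulty: they require about $n\log(nU)$ halvings of the error, and the numbers involved have about as many bits. Our algorithm has three ingredients.
\begin{itemize}
\item \emph{A central path with subsidies and taxes.} A bank pays fixed subsidies to all buyers and goods and recovers them by a tax on prices. As the tax rates go to zero, the prices grow and the subsidies become negligible. If the subsidies exceed the degrees by a polylogarithmic factor, the Newton matrix is close to the Laplacian of a sparse Eulerian digraph, and $\tO(\sqrt m)$ steps halve the tax rates.
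\item \emph{Steps in time $\tO(n)$.} We adapt the sampled steps and the expander decompositions of van den Brand et al.~\cite{BLN} to an asymmetric system whose weights differ by exponential factors.
\item \emph{A recursion on the precision.} In coordinates given by a maximum spanning tree, the next $k$ halvings depend only on the leading $\tO(k)$ bits of each number. This permits a recursion like that of the fast Euclidean algorithm~\cite{Sch}.
\end{itemize}
The combination of interior point methods with Laplacian solvers is due to Daitch and Spielman~\cite{DS}. Our potential function is that of Cohen, Lee, and Song~\cite{CLS}. Fast solvers for directed Laplacians are due to Cohen et al.~\cite{CKP,CKK}, and the final rounding follows the plan of~\cite{DM}.

Unlike the algorithms in~\cite{DGM,GV}, ours is randomized, and it is neither combinatorial nor strongly polynomial. It also falls short of the output size by a factor of $\tO(\sqrt m)$; see Section~\ref{sec:remarks}.

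Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:alg} states the algorithm, and Section~\ref{sec:analysis} analyzes it in exact arithmetic. Sections~\ref{sec:tree} to~\ref{sec:rec} implement it within the time bound, and Section~\ref{sec:round} extracts an exact equilibrium. The appendix contains a Laplacian solver that works with short numbers.

\section{Preliminaries}\label{sec:prelim}

We first aim at an $\eps$-equilibrium for a given $\eps\le1/2$. Let $N$ be a large constant multiple of $n+\log(U/\eps)$. From now on $\tO$ hides powers of $\log N$, and \emph{with high probability} means with probability at least $1-N^{-10}$. We rely on fewer than $N^6$ such events. Arithmetic on $b$-bit numbers takes time $\tO(b)$. A \emph{short number} is a floating point number whose mantissa and exponent have $O(\log N)$ bits.

A multigraph is a \emph{$\phi$-expander} if its conductance is at least $\phi$. Let $d(v)$ denote the degrees in such a graph and $\bar x$ the degree-weighted mean of a vector $x$. Cheeger's inequality states that
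\begin{equation}\label{eq:cheeger}
\sum_v d(v)(x_v-\bar x)^2\le 2\phi^{-2}\sum_{\text{edges }uv}(x_u-x_v)^2 .
\end{equation}

\begin{lemma}[{\cite{SW}, \cite[Section 4.1]{BBG}}]\label{lem:exp}
There is a $\phi=1/\log^{O(1)}N$ with the following property. Under adaptive insertions and deletions, the edges of a multigraph of size $N^{O(1)}$ can be kept partitioned into $\phi$-expanders such that each vertex lies in $\tO(1)$ of them. The changes to the partition are reported explicitly. The algorithm succeeds with high probability and takes amortized time $\tO(1)$ per initial edge and per update.
\end{lemma}

We also use Bernstein's inequality. Consider independent random vectors of mean zero in a Euclidean space, each of norm at most $a$, whose expected squared norms sum to at most $v$. Their sum has norm at least $y$ with probability at most $2\exp(-y^2/(2v+2ay/3))$~\cite{Pinelis}. For symmetric matrices and the spectral norm, the bound holds with an additional factor equal to the dimension, where $v$ is the norm of the sum of the expected squares~\cite{Tropp}.

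\paragraph{Parameters:} Let $\gamma>0$ be a small absolute constant, and let
\[ \lambda=\frac{20\ln N}{\gamma},\qquad \alpha=\frac\gamma\lambda,\qquad \chi=5\phi^{-2},\qquad K=\lceil\chi/\gamma^2\rceil,\qquad \zeta=N^{-A_1}. \]
A further constant $A_2$ governs the precision. We choose first $\gamma$ sufficiently small, and then $A_1$, $A_2$, and the constant factor in $N$ sufficiently large, in this order. Exponents written as $O(1)$ or $O(k)$ never depend on $A_1$ or $A_2$.

\paragraph{The Network:} Let $V$ be the set of buyers and goods, and let $o$ be an additional vertex, the bank. A \emph{state} $\sigma=(\pi,f,\tau)$ consists of positive numbers $\pi_v$ for $v\in V$, positive flows $f_e$ on the trade arcs defined below, and positive tax rates $\tau_j$. We write $p_j=\pi_{c_j}$ and $\beta_i=\pi_{b_i}$; one should think of $\beta_i$ as the money that $b_i$ pays for a unit of utility. The state defines a flow $w$ on the following arcs:
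\begin{enumerate}
\item a \emph{trade arc} $e=(b_i,c_j)$ with flow $f_e$ whenever $u_{ij}>0$;
\item an \emph{ownership arc} $(c_i,b_i)$ with flow $p_i$ for each $i$;
\item a \emph{subsidy arc} $(o,v)$ with flow $K_v$ for each $v\in V$;
\item a \emph{tax arc} $(c_j,o)$ with flow $\tau_jp_j$ for each $j$.
\end{enumerate}
The last three kinds are the \emph{linear arcs}. The letter $e$ always denotes a trade arc, and $\deg(v)$ is the number of trade arcs at $v$. The subsidies are fixed once and for all. They satisfy $K_v\ge K\deg(v)$, and their sum $Q$ lies in $[2Km,6Km]$.

For a vector $y$ on the arcs, $\partial y\in\mathbb{R}^V$ denotes inflow minus outflow. The \emph{surplus} of the state is $r=\partial w$. For $e=(b_i,c_j)$, the \emph{slack} $s_e$ and the \emph{deviation} $\nu_e$ are
\[ s_e=1-u_{ij}\beta_i/p_j,\qquad \nu_e=\ln(f_es_e). \]
We extend every $x\in\mathbb{R}^V$ by $x_o=0$ and write $\Delta_ax=x_{\hd(a)}-x_{\tl(a)}$. Then $\ip{\partial y}{x}=\sum_ay_a\Delta_ax$. The \emph{weight} of an arc is $\kappa_e=f_e^2$ for a trade arc and $\kappa_a=w_a$ for a linear arc. The weights define a norm and its dual,
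\[ \norm{x}^2=\sum_a\kappa_a(\Delta_ax)^2,\qquad \norm{d}_*=\max_{\norm x\le1}\ip dx . \]
The Cauchy--Schwarz inequality and the subsidy arcs, respectively, give
\begin{equation}\label{eq:basic}
\norm{\partial y}_*^2\le\sum_a y_a^2/\kappa_a,\qquad\quad \norm x_\infty^2\le\sum_v\deg(v)x_v^2\le\norm x^2/K .
\end{equation}

A state is \emph{$\theta$-central} if all slacks are positive, $\norm\nu_\infty\le\theta$, and $\norm r_*\le\theta\zeta$. \emph{Central} means $3\gamma$-central. In a central state $f_e\ge1/2$, since $s_e<1$. Moreover, $\ip r{\mathbf 1}=Q-\sum_j\tau_jp_j$ and $\norm{\mathbf 1}^2=Q+\sum_j\tau_jp_j$, and hence
\begin{equation}\label{eq:tax}
Q/2\le\sum_j\tau_jp_j\le2Q .
\end{equation}

\section{The Algorithm}\label{sec:alg}

Figure~\ref{fig:alg} gives an overview. The algorithm maintains a central state. It runs in \emph{phases}, each of which halves the tax rates. A phase consists of \emph{steps}, and a step consists of \emph{rounds}. We are free to choose the subsidies and the initial tax rates, and this makes the start easy.

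\begin{lemma}\label{lem:init}
In time $\tO(m\log U)$ one can find subsidies as above and a $\gamma$-central state with $p_j=1$ for all $j$, $r=0$, and $\sum_j\tau_j=Q$. The flows, subsidies, and tax rates are short numbers.
\end{lemma}
\begin{proof}
Let $\beta_i=(1-2^{-l})/\max_ju_{ij}$, where $l\ge1$ is minimal such that the sum of $1/s_e$ over the trade arcs at $b_i$ is at least $2K\deg(b_i)$. The sum is at most $2\deg(b_i)$ for $l=1$, it is at least $2^l$, and it at most doubles when $l$ is incremented. So $l=O(\log N)$ and the sum is at most $4K\deg(b_i)$. Let $f_e$ be $1/s_e$, rounded to a short number. Put $K_{b_i}=\sum_jf_{ij}-1$, $K_{c_j}=K\deg(c_j)$, and $\tau_j=K_{c_j}+\sum_if_{ij}-1$.
\end{proof}

\begin{figure}[t]
\centerline{\framebox{\parbox{0.93\textwidth}{
\begin{tabbing}
555\=555\=555\=555\=\kill
{\bf Part A:} Construct the state of Lemma~\ref{lem:init};\\[0.2em]
{\bf Repeat} $k=\Theta(\log(N/\eps))$ times (a phase):\\[0.2em]
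\>Set $\tau^0=\tau$;\\[0.2em]
\>{\bf Repeat} $1/(2\eta)$ times (a step):\\[0.2em]
\>\>Subtract $\eta\tau^0$ from $\tau$;\\[0.2em]
\>\>Change the flows by a sample of the vector $g$ in (\ref{eq:g});\\[0.2em]
\>\>{\bf For} $l=1,2,\ldots$ as long as $D_l>\gamma\zeta/2$ (a round):\\[0.2em]
\>\>\>Find a direction $h^l$ that satisfies (\ref{eq:accurate});\\[0.2em]
\>\>\>Change $\pi$ according to $h^l$ and the flows according to a sample of $\delta^l$;\\[0.2em]
{\bf Part B:} Extract an $\eps$-equilibrium and round it (Sections~\ref{sec:rec} and~\ref{sec:round}).
\end{tabbing}\vspace{-0.8em}}}}
\caption{The algorithm. Section~\ref{sec:rec} organizes the outer loop as a recursion.}\label{fig:alg}
\end{figure}

Let $\eta$ be the largest power of two not exceeding $\alpha/\sqrt Q$. A phase has $1/(2\eta)=\tO(\sqrt m)$ steps. We describe one of them. The symbols $\pi$, $f$, $s$, $\nu$, $w$ and the norms refer to the state at the beginning of the step.

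We first subtract $\eta\tau^0$ from the tax rates, where $\tau^0$ is their value at the beginning of the phase. Each rate drops by a fraction of at most $2\eta$. Let $w^+$ be the resulting flow on the linear arcs.

The trade flows are changed in a sparse way. Let $D_l=10\alpha2^{-l}$ and $\ell_e=\max_{\norm x\le1}(f_e\Delta_ex)^2\le1$, and let $\Lambda$ be a large multiple of $\gamma^{-2}\log N$. In round $l$ we have a vector $\delta^l$ of desired relative changes. We select each trade arc independently with a probability
\begin{equation}\label{eq:prob}
q_e\ge\min\{1,\ \Lambda(\ell_e+|\delta^l_e|/D_l)\}.
\end{equation}
We put $\tdelta^l_e=\delta^l_e/q_e$ for the selected arcs and $\tdelta^l_e=0$ for the others, and we add $f_e\tdelta^l_e$ to the flow on $e$.

Round $0$ pushes the deviations towards zero. We keep estimates $\bar\nu_e$ with $|\bar\nu_e-\nu_e|\le1/(10\lambda)$ and use
\begin{equation}\label{eq:g}
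\delta^0=g=-\alpha\,\sinh(\lambda\bar\nu)/\norm{\sinh(\lambda\bar\nu)}_2 .
\end{equation}
Functions are applied to vectors coordinatewise, and $g=0$ if $\bar\nu=0$.

The remaining $O(\log N)$ rounds remove the surplus. Define the matrix $J$ by
\begin{equation}\label{eq:J}
\ip{Jh}{x}=\sum_ef_e^2\,\Delta_eh\,\Delta_ex-\sum_{a\text{ linear}}w^+_a\,h_{\tl(a)}\,\Delta_ax .
\end{equation}
Let $r^l$ be the surplus before round $l\ge1$. A direction $h^l\in\mathbb{R}^V$ is \emph{accurate} if
\begin{equation}\label{eq:accurate}
\norm{h^l}\le4D_l\qquad\text{and}\qquad\norm{Jh^l-r^l}_*\le D_l/4 .
\end{equation}
We show in Lemma~\ref{lem:direction} that an accurate direction is found with high probability whenever $\norm{r^l}_*\le D_l$. In round $l$ we add $\pi_vh^l_v$ to the value of each vertex $v$, and we use $\delta^l_e=-f_e\Delta_eh^l$ for the flows. The flow on a linear arc $a$ changes by exactly $w_a^+h^l_{\tl(a)}$. Therefore
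\begin{equation}\label{eq:round}
r^{l+1}=r^l-Jh^l+\partial\big(f(\tdelta^l-\delta^l)\big).
\end{equation}

\section{The Analysis}\label{sec:analysis}

We show that the state remains central, and that a phase changes it only by polynomial factors.

\subsection{The Surplus.}

\begin{lemma}\label{lem:surplus}
Consider a step that starts in a central state. With high probability, $\norm{r^l}_*\le D_l$ holds for every $l\ge1$ for which the directions of the earlier rounds are accurate.
\end{lemma}
\begin{proof}
In each round considered, $\norm{\delta^l}_2\le4D_l$. The sampling error $\partial(f(\tdelta^l-\delta^l))$ is a sum of independent vectors of mean zero, one for each arc with $q_e<1$. The vector of $e$ has dual norm $\sqrt{\ell_e}\,|\tdelta^l_e-\delta^l_e|\le D_l/\Lambda$. The expected squared norms sum to at most $\sum_e\ell_e(\delta^l_e)^2/q_e\le16D_l^2/\Lambda$, where the sum is over these arcs. By Bernstein's inequality, the sampling error has dual norm at most $\gamma D_l$ with high probability.

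By (\ref{eq:basic}) and (\ref{eq:tax}), the tax cut changes the surplus by at most $2\eta\sqrt{2Q}\le3\alpha$, and $\norm{\partial(fg)}_*\le\alpha$. So $\norm{r^1}_*\le\zeta+4\alpha+\gamma D_0\le D_1$. Then (\ref{eq:round}) gives $\norm{r^{l+1}}_*\le D_l/4+\gamma D_l\le D_{l+1}$.
\end{proof}

\subsection{The Evolution of the Deviations.}

Our potential function is $\Phi=\sum_e\cosh(\lambda\nu_e)$. Primes denote values after the step. For the purpose of the next lemma, an inaccurate direction and all later directions of the step are replaced by zero.

\begin{lemma}\label{lem:potential}
A step from a central state changes all slacks and weights by factors $1\pm O(\alpha)$, and
\[ \Ex\,\Phi'\le\Big(1-\frac{\gamma}{2\sqrt m}\Big)\Phi+\gamma\sqrt m . \]
\end{lemma}
\begin{proof}
The constants in this proof do not depend on $\gamma$. Let $h=\sum_{l\ge1}h^l$, let $y_e=f_e\Delta_eh$, and let $Z=\sum_{l\ge0}(\tdelta^l-\delta^l)$. Then $\norm y_2\le\norm h=O(\alpha)$. Each $Z_e$ is a sum of martingale differences. By (\ref{eq:prob}), the $l$-th difference is at most $D_l$ in absolute value and has conditional variance at most $D_l|\delta_e^l|$. Hence $\Ex Z=0$, $\norm Z_\infty=O(\alpha)$, and $\norm{\Ex Z^2}_2=O(\alpha^2)$.

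We have $f'_e=f_e(1+g_e-y_e+Z_e)$ and $s'_e=s_e(1+\xi_e)$, where
\begin{equation}\label{eq:xi}
\xi_e=\Big(\frac1{s_e}-1\Big)\frac{\Delta_eh}{1+h_{\hd(e)}} .
\end{equation}
Here $1/s_e=(1\pm O(\gamma))f_e$. By (\ref{eq:basic}), $\norm h_\infty\le\gamma\norm h$ and $\sum_e(\Delta_eh)^2\le2\gamma^2\norm h^2$. Thus $\norm{\xi-y}_2=O(\gamma\alpha)$, and the first claim follows. Since $\ln(1+x)=x+O(x^2)$, we obtain $\nu'-\nu=g+Z+R$ with
\[ \norm{\Ex|R|}_2=O(\gamma\alpha),\qquad\norm{\Ex(\nu'-\nu)^2}_2=O(\alpha^2),\qquad\norm{\nu'-\nu}_\infty=O(\alpha)\le1/\lambda . \]
Let $\Psi=\norm{\cosh(\lambda\nu)}_2$. Taylor's formula, the Cauchy--Schwarz inequality, and $\lambda\alpha=\gamma$ give
\begin{align*}
\Ex\,\Phi'&\le\Phi+\lambda\ip{\sinh(\lambda\nu)}{\Ex(\nu'-\nu)}+2\lambda^2\ip{\cosh(\lambda\nu)}{\Ex(\nu'-\nu)^2}\\
&\le\Phi+\lambda\ip{\sinh(\lambda\nu)}{g}+O(\gamma^2)\Psi .
\end{align*}
The estimates satisfy $\norm{\sinh(\lambda\bar\nu)-\sinh(\lambda\nu)}_2\le\Psi/8$, and $\norm{\sinh(\lambda\nu)}_2\ge\Psi-\sqrt m$. So $\ip{\sinh(\lambda\nu)}{g}\le-\alpha(3\Psi/4-\sqrt m)$, and hence $\Ex\,\Phi'\le\Phi-\gamma\Psi/2+\gamma\sqrt m$. Finally, $\Psi\ge\Phi/\sqrt m$.
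\end{proof}

\begin{lemma}\label{lem:phase}
Let a phase start in a $2\gamma$-central state. Unless one of the high probability events fails, the following holds with high probability: all steps end in central states, and the last one ends in a $\gamma$-central state.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:surplus}, a step ends with a surplus of at most $\gamma\zeta/2$ in the old dual norm, and thus of at most $\gamma\zeta$ in the new one. Let $\Phi_i$ be the potential after $i$ steps if all earlier states are central and nothing has failed, and zero otherwise. Then $\Phi_0\le m\exp(2\gamma\lambda)=mN^{40}$, and Lemma~\ref{lem:potential} yields
\[ \Ex\,\Phi_i\le2m+\exp(-i\gamma/(2\sqrt m))\,mN^{40}. \]
A deviation above $3\gamma$ makes the potential at least $N^{60}/2$. At the end of the phase, $i\gamma/(2\sqrt m)\ge\lambda\sqrt{2K}/4\ge2\gamma\lambda$, so that $\Ex\,\Phi_i\le3m$, while a deviation above $\gamma$ makes the potential at least $N^{20}/2$. Apply Markov's inequality to each step.
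\end{proof}

These proofs are unaffected if rounding errors move $\nu$ (in each coordinate) and $r$ (in the dual norm) by up to $\zeta/N^2$ per round.

\subsection{The Change of the State in a Phase.}

Multiplying the bounds for the individual steps would only show that a phase changes the weights by factors exponential in $\sqrt m$. We need polynomial factors, and we get them by comparing two central states directly.

\begin{lemma}\label{lem:stable}
Let $\sigma$ and $\sigma'$ be central states with $\tau'=\vartheta\tau$, where $1/2\le\vartheta\le1$. Then all ratios $\pi'_v/\pi_v$, $s'_e/s_e$, and $\kappa'_a/\kappa_a$ lie between $N^{-O(1)}$ and $N^{O(1)}$.
\end{lemma}
\begin{proof}
Let $x_v=\sqrt{\pi'_v/\pi_v}$ and $z_v=x_v+1/x_v$. In this proof $x_o=1$. For an arc $a$ let
\[ Y_a=w_a\Delta_ax+w'_a\Delta_a(1/x)-\zeta\sqrt{\kappa_a}\,|\Delta_ax|-\zeta\sqrt{\kappa'_a}\,|\Delta_a(1/x)| . \]
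We have $\sum_aw_a\Delta_ax=\ip r{x-\mathbf 1}\le\zeta\norm{x-\mathbf 1}\le\zeta\sum_a\sqrt{\kappa_a}|\Delta_ax|$, and similarly for $w'$ and $1/x$. Hence $\sum_aY_a\le0$. We bound $Y_a$ from below for each arc $a=(u,v)$.

For an ownership or subsidy arc, $w'_a=x_u^2w_a$. By the inequality of the arithmetic and geometric means,
\[ Y_a=\frac{w_a(\Delta_ax)^2}{x_v}-\zeta\sqrt{w_a}\,|\Delta_ax|\Big(1+\frac1{x_v}\Big)\ge\frac{w_a(\Delta_ax)^2}{2x_v}-z_v . \]
For a subsidy arc, the right-hand side equals $K_v(z_v-2)/2-z_v$.

For a tax arc, $w_a'=\vartheta x_u^2w_a$ and $w_a\le2Q$. Therefore
\[ Y_a\ge w_a(1-x_u)(1-\vartheta x_u)-2\zeta\sqrt{w_a}\,|1-x_u|\ge-w_a-z_u. \]

For a trade arc $e$, let $R_e=\max(s_e/s'_e,s'_e/s_e)$. Assume first that $s_e'\le s_e$. The number $y=(x_v/x_u)^2=(1-s_e)/(1-s'_e)$ satisfies $s_e-s'_e\le1-y\le s_e$. So
\[ 0\le x_u-x_v\le x_us_e\qquad\text{and}\qquad \frac1{x_v}-\frac1{x_u}=\frac{y^{-1/2}-1}{x_u}\ge\frac{s_e-s'_e}{2x_u}. \]
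Since $f_es_e$ and $f'_es'_e$ are close to one, $Y_e\ge-2x_u+(R_e-1)/(3x_u)$. If $s'_e>s_e$, the same holds with $1/x$ in place of $x$, by exchanging the two states. In both cases $Y_e\ge-2z_u+(R_e-1)/(3z_u)$.

Summing over all arcs and using (\ref{eq:tax}), we obtain
\[ \sum_v\Big(\frac{K_v}2-2\deg(v)-2\Big)z_v+\sum_e\frac{R_e-1}{3z_{\tl(e)}}\le3Q . \]
Every coefficient in the first sum is at least one. Thus $z_v\le3Q$ and $R_e\le1+27Q^2$. The bound on the weights follows.
\end{proof}

\section{Tree Coordinates}\label{sec:tree}

Prices and flows become exponentially large, and slacks exponentially small. Slacks and surpluses are then differences of nearly equal numbers, and cannot be computed from the leading bits of $\pi$ and $f$. We introduce coordinates in which no such cancellation occurs.

Fix a central state $\sigma$. Let $T$ be a maximum spanning tree of the network, computed from weights that are correct up to a factor of two, and rooted at $o$. For $t\in T$, let $S_t$ be the set of vertices below $t$, and let $v_t$ be the end of $t$ in $S_t$. The \emph{path} of an arc is the path in $T$ from its tail to its head. Then
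\begin{equation}\label{eq:mst}
\kappa_a\le4\kappa_t\qquad\text{for every $t$ on the path of $a$.}
\end{equation}
In particular $\kappa_t\ge1$, because of the subsidy arcs. We store a vector $x$ of vertex values by its differences $\Delta_tx$, and a surplus vector $d$ by its sums $d(S_t)=\sum_{v\in S_t}d_v$. By (\ref{eq:mst}) and the identity $\ip dx=\sum_t\pm d(S_t)\Delta_tx$,
\begin{equation}\label{eq:equiv}
\norm x=N^{\pm O(1)}\max_t\sqrt{\kappa_t}\,|\Delta_tx|,\qquad\norm d_*=N^{\pm O(1)}\max_t|d(S_t)|/\sqrt{\kappa_t}.
\end{equation}

\begin{lemma}\label{lem:sums}
Let $x$ be given by its differences on $T$, and let $y$ be a flow on $z$ arcs. After $\tO(n)$ floating point operations, any difference $x_u-x_v$ can be evaluated with $\tO(1)$ operations. With $\tO(n+z)$ operations one can evaluate, for all $t$, the sums
\[ \partial y(S_t)=\sum_{a\text{ crosses }S_t}\pm y_a\qquad\text{and}\qquad\sum_{a\text{ crosses }S_t}\pm y_a(x_{\tl(a)}-x_{v_t}). \]
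Expand each result into terms $\Delta_{t'}x$, $y_a$, or $y_a\Delta_{t'}x$, respectively, along the tree paths involved. With relative precision $N^{-b}$, the error is at most $N^{-b+O(1)}$ times the largest term.
\end{lemma}
\begin{proof}
Call a path canonical if it leads from a vertex to its $2^i$-th ancestor or back. Every tree path consists of $O(\log n)$ canonical paths, and a canonical path of length greater than one consists of two canonical halves. Tabulate the change of $x$ along all canonical paths. This proves the first claim.

Each arc $a$ adds the pair $(y_a,y_ax')$ to each canonical piece of its path, where $x'$ is the change of $x$ along the earlier pieces. Now process the canonical paths by decreasing length. A path that holds $(y',y'')$ adds $(y',y'')$ to its first half and $(y',y''+y'x')$ to its second half, where $x'$ is the change of $x$ along the first half. In the end each tree edge holds one pair per direction, from which the two sums are read off. Only partial sums of the terms of a result enter its computation, which gives the error bound.
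\end{proof}

\subsection{Descriptions and Updates.}

Trade flows will always be short numbers, and the tax rates are known from the number of steps made. A \emph{$b$-description} of $\sigma$ consists of $T$, the exact trade flows, all $w_a$ and $s_e$ with relative error $N^{-b}$, and all $r(S_t)$ with absolute error $N^{-b}\sqrt{\kappa_t}$. It has $\tO(mb)$ bits.

The \emph{update} from $\sigma$ to a later state $\sigma'$ consists of the trade flows $f'$ and the differences on $T$ of the vector $\rho=\pi'/\pi$, where $\rho_o=1$. We regard the numbers in an update as exact. In other words, they define $\sigma'$, although $\sigma'$ is never written down in full. The update has \emph{order $k$} if
\[ \rho_v^{\pm1}\le N^{A_0k}/2,\qquad(\kappa'_a/\kappa_a)^{\pm1}\le N^{A_0k}/2,\qquad\norm{\rho-\mathbf 1}\le N^{2A_0k} \]
for all $v$ and $a$. The norm is that of $\sigma$. The absolute constant $A_0$ is chosen such that any initial part of a phase has order one. This is possible. The first two bounds follow from Lemma~\ref{lem:stable}. For the third, $\ln\rho$ is the sum of the vectors $\ln(1+h)$ of the individual steps, each of which has norm $N^{O(1)}$ by the same lemma, and $|\Delta_a\rho|\le\norm\rho_\infty|\Delta_a\ln\rho|$.

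\begin{lemma}\label{lem:apply}
Suppose we are given a $b$-description of a central state $\sigma$ and an update of order $k$, with numbers of $\tO(b)$ bits, to a central state $\sigma'$. Let $b\ge A_2k$.
\begin{enumerate}
\item A $(b-O(k))$-description of $\sigma'$ can be computed in time $\tO(mb)$.
\item If $\rho$ is changed by a vector of norm at most $N^{-b+O(k)}$, then each $\nu'_e$, each $\ln\kappa'_a$, and $r'$ (in the dual norm of $\sigma'$) change by at most $N^{-b+O(k)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:sums} with relative precision $N^{-b}$. All differences satisfy $|\Delta_t\rho|\le N^{O(k)}/\sqrt{\kappa_t}\le N^{O(k)}$. So we obtain each $\rho_v$, and hence each $w'_a$, with relative error $N^{-b+O(k)}$. For $e=(u,v)$ we have
\begin{equation}\label{eq:news}
s'_e=(\rho_us_e+\Delta_e\rho)/\rho_v .
\end{equation}
By (\ref{eq:mst}), the terms of $\Delta_e\rho$ are at most $N^{O(k)}/f_e\le N^{O(k)}s'_e$. This gives $s'_e$ with the required error.

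Let $\hat w$ be $w$ with the flow on the ownership arcs set to zero. The net flow into $S_t$ on the ownership arcs is $r(S_t)-\partial\hat w(S_t)$. Therefore
\begin{equation}\label{eq:newr}
r'(S_t)=\rho_{v_t}\big(r(S_t)-\partial\hat w(S_t)\big)+\partial\hat w'(S_t)+\sum_a\pm w_a(\rho_{\tl(a)}-\rho_{v_t}),
\end{equation}
where the sum is over the ownership arcs crossing $S_t$. We claim that every term is at most $N^{O(k)}\sqrt{\kappa_t}$. A trade arc crossing $S_t$ has flow $\sqrt{\kappa_e}\le2\sqrt{\kappa_t}$, a subsidy or tax arc has flow at most $2Q$, and the new flows are larger by at most $N^{O(k)}$. If $a$ is an ownership arc and $t'$ lies between $\tl(a)$ and $v_t$, then both $t$ and $t'$ lie on the path of $a$. Hence $w_a\le4\sqrt{\kappa_t\kappa_{t'}}$ and $w_a|\Delta_{t'}\rho|\le N^{O(k)}\sqrt{\kappa_t}$. This proves the claim. So we obtain $r'(S_t)$ with error $N^{-b+O(k)}\sqrt{\kappa_t}$. Applying the same estimates to a change of $\rho$ proves the second statement.

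It remains to change the tree. Compute a tree $T'$ for $\sigma'$. We have $r'=\partial y$ for the flow $y_t=\pm r'(S_t)$ on $T$, so Lemma~\ref{lem:sums} yields the coordinates of $r'$ with respect to $T'$. If $t$ contributes to the coordinate of $t'\in T'$, then $\kappa_t\le N^{O(k)}\kappa'_t\le N^{O(k)}\kappa'_{t'}$. Thus the errors are as required.
\end{proof}

\subsection{Eulerian Systems.}

Let $\omega\ge0$ be a circulation in some digraph on $V\cup\{o\}$. Its \emph{Laplacian} $L_\omega$ is defined by
\begin{equation}\label{eq:L}
\ip{L_\omega h}{x}=-\sum_a\omega_a\,h_{\tl(a)}\,\Delta_ax=\sum_a\omega_a\,x_{\hd(a)}\,\Delta_ah .
\end{equation}
The two expressions agree since $\sum_a\omega_a\Delta_a(hx)=0$. So $\ip{L_\omega h}{h}=\frac12\sum_a\omega_a(\Delta_ah)^2$, and reversing all arcs transposes $L_\omega$. Our circulations have exponentially large values. The next lemma reduces them to a polynomial range; a reduction with the same purpose appears in~\cite{CKP}.

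\begin{lemma}\label{lem:solve}
Let $\omega$ be a circulation on $\tO(n)$ arcs such that
\begin{enumerate}
\item[(a)] $\omega_a\le N^{O(1)}\kappa_t$ for every $t$ on the path of $a$, and
\item[(b)] $\ip{L_\omega x}{x}\ge N^{-O(1)}\norm x^2$ for all $x$.
\end{enumerate}
For every constant $A$ there is a constant $A'$ such that the following holds. Given $d$, and each $\omega_a$ up to an error of $N^{-A'}$ times the least $\kappa_t$ on its path, one can compute in time $\tO(n)$, with high probability, a vector $h$ with $\norm{L_\omega h-d}_*\le N^{-A}\norm d_*$. Input and output are in tree coordinates.
\end{lemma}
\begin{proof}
Write $h=\sum_ty_t\mathbf 1_{S_t}/\sqrt{\kappa_t}$. The system becomes $My=\hat d$, where
\[ M_{tt'}=\ip{L_\omega\mathbf 1_{S_{t'}}}{\mathbf 1_{S_t}}/\sqrt{\kappa_t\kappa_{t'}},\qquad\hat d_t=d(S_t)/\sqrt{\kappa_t}. \]
By (\ref{eq:equiv}) we may measure errors in the Euclidean norm. Let $\mu(t,t')=\min(\kappa_t/\kappa_{t'},\kappa_{t'}/\kappa_t)^{1/2}$. For this entry, the first expression in (\ref{eq:L}) involves only arcs crossing $S_t$, and the second only arcs crossing $S_{t'}$. So (a) gives $|M_{tt'}|\le N^{O(1)}\mu(t,t')$.

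For $I\subseteq T$, the principal submatrix $M_I$ represents the Laplacian of the digraph in which $T\setminus I$ is contracted. It is invertible by (b). We claim that
\begin{equation}\label{eq:decay}
|(M_I^{-1})_{t't}|\le N^{O(1)}\mu(t,t').
\end{equation}
Let $h$ be the vector given by column $t$ of $M_I^{-1}$. In the contracted digraph, $L_\omega h$ has the values $\pm\sqrt{\kappa_t}$ at the ends of $t$ and is zero elsewhere. Take a threshold $\theta$, and let $x$ be the indicator of $\{v:h_v>\theta\}$, shifted so that $x_o=0$. Since $\omega$ is a circulation,
\[ \sqrt{\kappa_t}\ge\ip{L_\omega h}{x}=-\sum_a\omega_a(h_{\tl(a)}-\theta)\Delta_ax=\sum_{a:\,\Delta_ax\ne0}\omega_a|h_{\tl(a)}-\theta| . \]
Letting $\theta$ tend to $h_{\hd(a)}$ from the side of $h_{\tl(a)}$ shows that $\omega_a|\Delta_ah|\le\sqrt{\kappa_t}$ for every arc. The ends of $t'$ are joined by an undirected path of arcs with $\omega_a\ge N^{-O(1)}\kappa_{t'}$; otherwise the indicator of a component of these arcs would violate (b). Hence $\sqrt{\kappa_{t'}}|\Delta_{t'}h|\le N^{O(1)}\sqrt{\kappa_t/\kappa_{t'}}$. The same argument for the reversed digraph bounds the entry by $N^{O(1)}\sqrt{\kappa_{t'}/\kappa_t}$. This proves (\ref{eq:decay}).

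Let $R$ be a large power of $N$, let $I_j=\{t:R^j\le\kappa_t<R^{j+1}\}$, and let $I_j^+=I_{j-1}\cup I_j\cup I_{j+1}$. For each nonempty $I_j$, let $y^j$ solve the system with matrix $M_{I_j^+}$ and right-hand side $\hat d|_{I_j}$. The residual $My^j-\hat d|_{I_j}$ vanishes on $I_j^+$. For $t\in I_j$ and $t''\notin I_j^+$ we have $\mu(t'',t')\mu(t',t)\le\mu(t'',t)\le R^{-1/2}$. So $\sum_jy^j$ solves the full system with a residual of at most $N^{O(1)}R^{-1/2}\norm{\hat d}_2$.

Consider the contracted digraph for $I_j^+$. By (a), its arcs other than loops have $\omega_a\le R^{j+3}$. If $N^{-A'}\le R^{-4}$, their values are known up to $R^{j-2}$. Delete the arcs whose given value is below $R^{j-2}$, and add $N^3R^{j-2}$ to the diagonal of the Laplacian. This changes $M_{I_j^+}$ by $N^{O(1)}/R$, and so it changes $y^j$ by at most $N^{O(1)}R^{-1}\norm{\hat d}_2$. The new Laplacian is diagonally dominant in its rows and columns. After division by $R^{j-2}$, the margin is at least one and the entries are polynomial in $N$. Lemma~\ref{lem:app} in the appendix solves this system to any inverse polynomial accuracy. Every arc and every tree edge occurs in $O(1)$ of the systems. The contracted vertex that contains a given vertex is found by binary search in an Euler tour of $T$. So the total time is $\tO(n)$.
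\end{proof}

\section{The Implementation of a Phase}\label{sec:phase}

We are given an $A_2$-description of the state at the beginning of the phase. Its tree $T$ is used throughout the phase, and $\kappa_t$ denotes the initial weight of $t$. By Lemma~\ref{lem:stable}, (\ref{eq:mst}) and (\ref{eq:equiv}) remain true for the current weights and norms, up to factors $N^{O(1)}$.

We store the update from the initial to the current state in short numbers. A round adds $\rho h^l$ to it, where $\rho$ is the value at the beginning of the step. The differences of this product are given by
\begin{equation}\label{eq:product}
\Delta_a(xy)=x_{\hd(a)}\Delta_ay+y_{\tl(a)}\Delta_ax .
\end{equation}
By the estimates in the proof of Lemma~\ref{lem:apply}, rounding the differences and the flows moves $\nu$ and $r$ by $N^{-A_2+O(1)}\le\zeta/N^2$, which the analysis tolerates. We maintain the numbers $\partial f(S_t)$ by applying Lemma~\ref{lem:sums} to the changed arcs. If $\tO(n)$ arcs change in a round, (\ref{eq:newr}) yields the current surplus in time $\tO(n)$, and (\ref{eq:news}) yields any single slack in time $\tO(1)$. It remains to sample the arcs, to maintain $\bar\nu$, and to find the directions.

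\subsection{Sampling and the Estimates.}

A trade arc has \emph{class} $k\ge-1$ if $2^k\le f_e<2^{k+1}$. The \emph{$k$-clusters} are the components formed by the tree edges with $\kappa_t\ge4^k/\zeta^2$. Let $[v]_k$ be the top vertex of the $k$-cluster of $v$; the canonical paths allow us to find it in time $\tO(1)$. For all $x$,
\begin{equation}\label{eq:cluster}
2^k|x_v-x_{[v]_k}|\le\zeta N^{O(1)}\norm x .
\end{equation}
The multigraph $G_k$ has an edge $[u]_k[v]_k$ for each arc $(u,v)$ of class $k$ with $[u]_k\ne[v]_k$. The other arcs of class $k$ are \emph{internal}. The path of a noninternal arc leaves the cluster of either end through an edge $t$ with $N^{-O(1)}4^k\le\kappa_t<4^k/\zeta^2$. A tree edge satisfies this for $O(\log N)$ values of $k$. So the graphs $G_k$ have $\tO(n)$ nonisolated vertices altogether.

We decompose each $G_k$ into expanders by Lemma~\ref{lem:exp}. At the end of a step, every arc whose flow has changed is deleted and inserted again. There are $\tO(n)$ pairs $(X,v)$ of an expander $X$ and a vertex $v$ of $X$. Let $d_X(v)$ be the degree of $v$ in $X$. For an expander $X$ of $G_k$ and a vector $x$, let $x^X_v=2^k|x_v-\bar x|$, where $\bar x$ is the degree-weighted mean of $x$ on $X$. All these numbers can be computed in time $\tO(n)$, with negligible error, from the differences between $x_v$ and the value at a fixed vertex of $X$. By (\ref{eq:cheeger}) and (\ref{eq:cluster}),
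\begin{equation}\label{eq:poincare}
\sum_{(X,v)}d_X(v)(x_v^X)^2\le\chi\norm x^2,\qquad\text{and hence}\qquad\sum_{(X,v)}d_X(v)\,x^X_v\le\sqrt{2m\chi}\,\norm x .
\end{equation}
If the arc $e$ corresponds to the edge $uv$ of $X$, then
\begin{equation}\label{eq:edge}
f_e|\Delta_ex|\le2x^X_u+2x^X_v+N^{-10}\norm x .
\end{equation}
For an internal arc, the last term alone is a bound.

\begin{lemma}\label{lem:sample}
A sample with (\ref{eq:prob}) and $q_e\ge1/m$ can be drawn in expected time $\tO(n)$. The estimates $\bar\nu$ can be maintained in amortized time $\tO(n)$ per step.
\end{lemma}
\begin{proof}
By (\ref{eq:poincare}) and (\ref{eq:edge}), $\ell_e\le12\chi/d_X(u)+12\chi/d_X(v)+3N^{-20}$. In a round $l\ge1$, each pair $(X,v)$ marks each of its edges independently with probability $\min\{1,50\Lambda(\chi/d_X(v)+(h^l)^X_v/D_l)\}$. In addition, every trade arc is marked with probability $\min\{1,\Lambda/m\}$. An arc is selected if it is marked at least once. The resulting $q_e$ is easily computed. It is at least the largest of the marking probabilities and thus satisfies (\ref{eq:prob}). By (\ref{eq:poincare}), the expected number of marks is $\tO(n+\sqrt m)=\tO(n)$. We keep the lists in search trees and jump from one mark to the next by geometrically distributed distances.

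We keep the estimates as multiples of $1/(100\lambda)$, with one list of arcs for each of the $O(\lambda)$ values. The vector $g$ is constant on each list. In round $0$ we proceed as above with $h^0=0$, and these lists also mark $e$ with probability $\min\{1,50\Lambda|g_e|/D_0\}$. This adds $\tO(\sqrt m)$ marks in expectation.

We recompute $\bar\nu_e$ whenever $f_e$ changes or $e$ moves to another expander. Each pair $(X,v)$ also has a counter, to which a step with total direction $h$ adds $h^X_v$. If the counter exceeds $1/(200\lambda)$ at the end of a step, we reset it and recompute the estimates of its $d_X(v)$ arcs. By (\ref{eq:xi}), a step changes $\ln s_e$ by at most $2f_e|\Delta_eh|$. So (\ref{eq:edge}) shows that no estimate is off by more than $1/(10\lambda)$. By (\ref{eq:poincare}), the counters cause $\tO(\sqrt m)$ recomputations per step, amortized.
\end{proof}

\subsection{The Directions.}

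The matrix $J$ is dense, and its directed part does not come from a circulation, because the trade flows are missing from the second sum in (\ref{eq:J}). We add a sparse substitute for them. The subsidies ensure that this changes $J$ only slightly.

\begin{lemma}\label{lem:direction}
If a step starts in a central state and $\norm{r^l}_*\le D_l$, an accurate direction is found in time $\tO(n)$ with high probability.
\end{lemma}
\begin{proof}
We build a circulation $\omega$ from four parts and compare their contributions to the first expression in (\ref{eq:L}) with (\ref{eq:J}).

First, we sample the trade arcs as in Lemma~\ref{lem:sample}, with $q_e\ge\min\{1,\Lambda\ell_e\}$. A selected arc $e$ and its reverse both get the value $f_e^2/q_e$. Together they contribute $(f_e^2/q_e)\Delta_eh\Delta_ex$. This is the spectral sparsification of~\cite{SS}. By the matrix Bernstein inequality, the total contribution differs from the first sum in (\ref{eq:J}) by at most $\gamma\norm h\norm x$ for all $h$ and $x$, with high probability.

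Second, each linear arc gets the value $w_a$. Since $w$ and $w^+$ differ only on the tax arcs, this reproduces the second sum in (\ref{eq:J}) up to $2\eta\norm h\norm x$.

Third, consider an expander $X$ of $G_k$. For each of its vertices we maintain the total flow on the arcs of $X$ that leave it and the total flow on those that enter it. The two numbers sum to at most $2^{k+1}d_X(v)$. Matching these supplies and demands greedily gives a flow $y$ on at most twice as many arcs as $X$ has vertices. It satisfies
\[ \sum_a2^{-k}y_ah_{\tl(a)}^2\le2\sum_{e\in X}h_{[\tl(e)]_k}^2,\qquad\sum_a2^ky_a(\Delta_ax)^2\le4\sum_vd_X(v)(x^X_v)^2 . \]
Summed over all $X$, the first bound is at most $5\norm h^2/K$ by (\ref{eq:basic}) and (\ref{eq:cluster}), and the second is at most $4\chi\norm x^2$. By the Cauchy--Schwarz inequality, these flows contribute at most $\sqrt{20\chi/K}\norm h\norm x\le5\gamma\norm h\norm x$.

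The flows of the third part have the same surplus as the trade flows would have if both ends of each arc of class $k$ were moved to the tops of their $k$-clusters. By (\ref{eq:cluster}) and $\norm r_*\le\zeta$, the first three parts together therefore have a surplus of dual norm $\zeta N^{O(1)}$. The fourth part cancels this surplus along $T$. It uses arcs parallel or antiparallel to the tree edges $t$, with values at most $\zeta N^{O(1)}\sqrt{\kappa_t}$. By (\ref{eq:basic}), it contributes at most $\zeta N^{O(1)}\norm h\norm x$.

Altogether, $\norm{(L_\omega-J)h}_*\le7\gamma\norm h$. The first two parts alone show that
\[ \ip{L_\omega h}{h}=\tfrac12\sum_a\omega_a(\Delta_ah)^2\ge\norm h^2/3 , \]
which is condition (b) of Lemma~\ref{lem:solve}. Condition (a) is clear except for the third part. If $t$ separates two vertices of an expander of $G_k$, then $t$ lies within a $k$-cluster or on the path of an arc of class $k$. So $\kappa_t\ge N^{-O(1)}4^k$, whereas $y_a\le m2^{k+1}$.

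The fourth part need not be computed: for large $A_1$, zero is a sufficiently good approximation of its values. Lemma~\ref{lem:solve} now yields $h$ with $\norm{L_\omega h-r^l}_*\le\gamma D_l$. Then $\norm h\le3(1+\gamma)D_l\le4D_l$ and $\norm{Jh-r^l}_*\le29\gamma D_l\le D_l/4$.
\end{proof}

The data structures are set up in time $\tO(m)$, and there are $\tO(\sqrt m)$ steps. Since $m\le n\sqrt m$, we may summarize this section and Lemma~\ref{lem:phase} as follows.

\begin{lemma}\label{lem:base}
Given an $A_2$-description of a $2\gamma$-central state, one can compute in expected time $\tO(n\sqrt m)$ an update of order one, in short numbers, that halves the tax rates and leads to a $\gamma$-central state, unless one of the high probability events fails.
\end{lemma}

\section{The Recursion}\label{sec:rec}

\begin{lemma}\label{lem:rec}
Let $k\le N$ be a power of two. Given an $A_2k$-description of a $2\gamma$-central state, one can compute in expected time $\tO(kn\sqrt m)$ an update of order $k$, with numbers of $\tO(k)$ bits, that divides the tax rates by $2^k$ and leads to a $(\gamma+N^{-1}\log_2k)$-central state, unless one of the high probability events fails.
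\end{lemma}
\begin{proof}
For $k=1$ this is Lemma~\ref{lem:base}. For $k>1$, truncate the input to an $A_2k/2$-description and compute recursively an update $\rho^1$ for the first $k/2$ phases. The resulting state $\sigma'$ is $2\gamma$-central. Apply Lemma~\ref{lem:apply} to the untruncated description. The loss $O(k)$ does not depend on $A_2$, so we obtain an $A_2k/2$-description of $\sigma'$, with a tree $T'$. Compute recursively an update $\rho^2$ for the next $k/2$ phases.

We return the trade flows of the second update and the product $\rho=\rho^1\rho^2$. The ratios of the vertex values and of the weights are bounded by $N^{A_0k}/4$. By (\ref{eq:product}),
\[ \norm{\rho-\mathbf 1}\le N^{A_0k/2}N^{A_0k/4}N^{A_0k}+N^{A_0k/2}N^{A_0k}\le N^{2A_0k}/2 . \]
For $t\in T$, we compute $\Delta_t\rho^2$ as a sum along the path of $t$ in $T'$. By (\ref{eq:mst}) for $\sigma'$, its terms are at most $N^{O(k)}/\sqrt{\kappa_t}$. So (\ref{eq:product}), evaluated with relative precision $N^{-A_2k}$, yields $\rho$ up to a vector of norm $N^{-A_2k+O(k)}$. By the second part of Lemma~\ref{lem:apply}, the rounded update still has order $k$, and the rounding increases the centrality parameter by at most $1/N$.

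Outside the two recursive calls we spend time $\tO(mk)$. The recursion has depth $\log_2k$ and $k$ leaves, and the time bound follows.
\end{proof}

\begin{theorem}\label{thm:approx}
With probability at least $1-1/N$, the algorithm computes an $\eps$-equilibrium with $\tO(m\log U+n\sqrt m\log(1/\eps))$ bit operations.
\end{theorem}
\begin{proof}
Let $k=\Theta(\log(N/\eps))$ be a sufficiently large power of two. An $A_2k$-description of the initial state is computed directly, in time $\tO(m(k+\log U))$. Lemmas~\ref{lem:rec} and~\ref{lem:apply} give an $(A_2k-O(k))$-description of the final state, and its vector $\pi$ with the same relative precision. Weights and inverse slacks are at most $N^{O(k)}$, so the errors are negligible in what follows. Let $P=\max_jp_j$. Since $\sum_j\tau_j=2^{-k}Q$, (\ref{eq:tax}) gives $P\ge2^{k-1}$.

Cancel the surplus along the final tree. This turns $w$ into a circulation and changes the flow on a tree edge $t$ by $|r(S_t)|\le\sqrt{\kappa_t}/2$. So the trade flows now lie in $[0,2/s_e]$, the flows on the ownership arcs differ from the prices by at most $\sqrt P$, and the subsidy and tax arcs carry $O(Q)$ each. Set the flow to zero on the trade arcs with $s_e>P^{-1/2}$; each of them carries at most $2\sqrt P$. The remaining trade flows satisfy the equilibrium equations with a total error of $N^{O(1)}\sqrt P\le\eps P/2$.

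All slacks are positive, so $\max_lu_{il}/p_l\le1/\beta_i$. An arc that still carries flow has $u_{ij}/p_j=(1-s_e)/\beta_i\ge(1-\eps/2)/\beta_i$. Hence we have an $\eps$-equilibrium. This can be checked within the time bound. We stop a run that exceeds a constant multiple of the expected time, and repeat $O(\log N)$ times.
\end{proof}

\section{Rounding to an Exact Equilibrium}\label{sec:round}

As in~\cite{DM}, we identify a nonsingular linear system whose solution is an equilibrium. Let $L=n\log(nU)$ and $G=4nU$.

\begin{lemma}\label{lem:ratio}
In an $\eps$-equilibrium with $\max_jp_j=1$ and $\eps\le G^{-n}$, all prices are at least $G^{1-n}$.
\end{lemma}
\begin{proof}
Otherwise, sort the prices in decreasing order and consider the first drop by a factor of more than $G$. It yields a nonempty proper set $S$ of agents and a number $y\ge G^{1-n}$ such that the prices in $S$ are at least $y$ and all others are below $y/G$. Some $i\in S$ has $u_{ij}\ge1$ for some $j\notin S$, and so $u_{ij}/p_j>G/y$. The goods in $S$ offer a ratio of at most $U/y$. Hence the entire outflow of $b_i$, which is at least $y-\eps$, goes to goods outside $S$. These receive at most $ny/G+\eps<y-\eps$, a contradiction.
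\end{proof}

\begin{lemma}\label{lem:round}
Let $\eps=G^{-20n}$. Given an $\eps$-equilibrium with numbers of $\tO(L)$ bits, an exact equilibrium can be computed in time $\tO(mL)$.
\end{lemma}
\begin{proof}
Scale to $\max_jp_j=1$, and put $\beta_i=\min_jp_j/u_{ij}$. All slacks are nonnegative, and the arcs with flow have slack at most $\eps$. We push flow around undirected cycles of the support until the support is a forest $F_0$. With dynamic trees~\cite{ST} this takes $O(m\log n)$ additions and comparisons.

Call the components formed by $F_0$ and the ownership arcs \emph{blocks}. For each trade arc $e=(b_i,c_j)$, draw an arc of length $1/(1-s_e)\ge1$ from the block of $c_j$ to the block of $b_i$. The resulting digraph is strongly connected. By Dijkstra's algorithm, compute for each block the least product of lengths along a path from the block of $c_1$. Multiply $p$, $\beta$, and $f$ on the block by this product. The slacks within a block do not change, all slacks remain nonnegative, and the slacks on the shortest path tree become zero. With a precision of $\tO(L)$ bits, this holds up to an error of $\eps$.

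Let $F$ consist of $F_0$ and the trade arcs of the shortest path tree. Then $F$ is a forest, and together with the ownership arcs it connects $V$. By Lemma~\ref{lem:ratio}, the error in each equilibrium equation was at most $\eps G^n$ times the price in that equation, and the scaling preserves this. So we have an $\eps'$-equilibrium with $\eps'=4nG^n\eps$. We scale it to $\max_jp_j=1$, and Lemma~\ref{lem:ratio} applies again.

Consider the following linear system in the unknowns $p$, $\beta$, and $(f_e)_{e\in F}$:
\[ u_{ij}\beta_i=p_j\ \text{ for }(b_i,c_j)\in F,\qquad\sum_jf_{ij}=p_i,\qquad\sum_if_{ij}=p_j,\qquad p_1=1 . \]
One of the $2n$ flow equations is implied by the others, and without it the system is square. We claim that it is nonsingular. Contract the trees of $F$. The ownership arcs form a weakly connected digraph on the contracted vertices. It is strongly connected, since otherwise some set would be entered by a flow of at least $G^{1-n}>\eps'$ and left by none. In a solution of the homogeneous system, $(p,\beta)$ is, on each tree, a multiple of a fixed positive vector. Summing the flow equations over each tree shows that the multipliers satisfy the balance equations of an irreducible Markov chain. So they are all positive, all negative, or all zero. Since $p_1=0$, they are zero. Then $f=0$, because $F$ is a forest.

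The matrix is integral and has at most $4n$ rows, each of norm at most $G$. By Hadamard's inequality, its minors are at most $D=G^{4n}$. So the solution $(p^*,\beta^*,f^*)$ has a common denominator of at most $D$. Our approximate solution, divided by $p_1$, satisfies each equation up to $G^n\eps'$. It therefore differs from the exact solution by at most $4nDG^n\eps'\le G^{-12n}$ in each coordinate. It follows that $p^*>0$, and that the numbers $f^*_e$ and $p^*_j-u_{ij}\beta^*_i$ are greater than $-1/D$ and hence nonnegative. Thus $(p^*,f^*)$ is an equilibrium. Since $G^{-12n}<1/(2D^2)$, each of its $O(n)$ coordinates is recovered from the approximation by a continued fraction expansion, in time $\tO(L)$~\cite{Sch}.
\end{proof}

\begin{theorem}\label{thm:main}
An exact equilibrium of a linear Arrow-Debreu market with $n$ agents and $m$ nonzero integer utilities bounded by $U$ can be computed with an expected number of $n^2\sqrt m\,\log U\cdot\log^{O(1)}(n\log U)$ bit operations. The output is always correct.
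\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:approx} with $\eps=G^{-20n}$, and then Lemma~\ref{lem:round}. We have $\log(1/\eps)=O(L)$ and $N=O(L)$, so the time is $\tO(n\sqrt m\,L)$. The equilibrium conditions can be checked exactly in time $\tO(mL)$. If the check fails or the time bound is exceeded, we start again.
\end{proof}

\section{The Size of the Output}\label{sec:remarks}

Let $U\ge4$ and $q=\lfloor\sqrt U\rfloor$. Consider the market with $u_{i,i-1}=1$, $u_{ii}=q$, and $u_{i,i+1}=q^2$ wherever the indices exist, and all other utilities zero. In an equilibrium, $f_{i,i+1}=f_{i+1,i}$ for all $i$.

Suppose that $p_{i+1}>qp_i$. Then $b_i$ does not buy $c_{i+1}$, and so $b_{i+1}$ does not buy $c_i$. Since $b_{i+1}$ prefers $c_i$ to $c_{i+1}$, it must buy $c_{i+2}$, which requires $p_{i+2}\le q^2p_i<qp_{i+1}$. But then $b_{i+2}$ does not buy $c_{i+1}$, a contradiction. The case $p_{i+1}<qp_i$ is symmetric. So the prices are proportional to $q^i$, and under any scaling they take $\Omega(n^2\log U)$ bits when written as fractions in binary.

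The running time in Theorem~\ref{thm:main} is therefore within a factor of $\tO(\sqrt m)$ of the worst-case size of the output, and its dependence on $\log U$ is nearly optimal. We have not been able to remove the factor $\sqrt m$, which is the number of steps in a phase. Whether time $n^{2+o(1)}\log U$ is attainable remains open.

\section*{Appendix: A Solver with Short Numbers}
\setcounter{section}{1}\setcounter{theorem}{0}\renewcommand{\thesection}{\Alph{section}}

The nearly linear time solver in~\cite{CKK} is analyzed in exact real arithmetic. Since we count bit operations, we include a proof of what we need. The sparsification is that of~\cite{CKP}, and the squaring identity is that of~\cite{PS}.

\begin{lemma}\label{lem:app}
Let $P\ge N$ be polynomial in $N$. Let $D$ be a diagonal matrix of dimension $n'\le N$ with entries in $[1,P]$. Let $Y\ge0$ have $z$ nonzero entries, and suppose that row $v$ and column $v$ of $Y$ each sum to at most $(1-1/P)D_{vv}$, for all $v$. Then a system with matrix $D-Y$ can be solved with relative error $1/P$ with $\tO(n'+z)$ bit operations, with high probability.
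\end{lemma}
\begin{proof}
Let $k=\Theta(\log P)$ be large, and let $\delta$ be a small multiple of $1/k^2$.

View a nonnegative matrix $X$ as a weighted bipartite graph between rows and columns, and suppose that it is a $\phi$-expander. Draw $\tO(1)$ samples per vertex, each by choosing a uniformly random vertex and then an incident edge in proportion to its weight. Divide the weight of each sampled edge by its expected number of occurrences. Let $\delta'$ be a small multiple of $\delta\phi^2$. By Bernstein's inequalities, the degrees are preserved up to factors $1\pm\delta'$, and the error matrix, normalized by the square roots of the degrees, has norm at most $\delta'$. Multiply the sample by $1-\delta'$ and restore the degrees by matching the deficits greedily. The resulting sparse matrix $\tilde X$ has normalized error $O(\delta')$. Since $\tilde X-X$ has zero row and column sums, we may shift $x$ and $y$ by constants in $x^\top(\tilde X-X)y$. So (\ref{eq:cheeger}) gives
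\[ |x^\top(\tilde X-X)y|\le O(\delta'\phi^{-2})\Big(\sum_{u,v}X_{uv}(x_u-x_v)^2\Big)^{1/2}\Big(\sum_{u,v}X_{uv}(y_u-y_v)^2\Big)^{1/2}. \]
By the Cauchy--Schwarz inequality, this bound extends to a sum of expanders that are sparsified separately. Also, $\sum X_{uv}(x_u-x_v)^2\le2x^\top(D-X)x$ if $D$ bounds the row and column sums of $X$.

Put $Y_0=Y$. The matrix $Y_iD^{-1}Y_i$ is a sum of $n'$ matrices of rank one. Each is an expander and can be sampled without being written down. Sparsify them, round the entries down to $O(\log N)$ binary digits, and split the result into one unweighted graph per digit. Decompose these graphs by Lemma~\ref{lem:exp}, sparsify again, and round down. This gives $Y_{i+1}$ with $\tO(n')$ entries. Row and column sums do not grow in this process, so $W_i=D^{-1/2}Y_iD^{-1/2}$ has norm at most $(1-1/P)^{2^i}$. We stop with $W_k=0$. Let $|x|_i^2=x^\top(I-W_i)x$, which lies between $\norm x_2^2/P$ and $2\norm x_2^2$. For all $i<k$, the matrix $E_{i+1}=W_i^2-W_{i+1}$ satisfies
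\[ |x^\top E_{i+1}y|\le\delta\,|x|_{i+1}|y|_{i+1}. \]

Let $B_i=(I+W_i)/\sqrt2$. Then $(I-W_i)^{-1}=\frac12I+B_i(I-W_i^2)^{-1}B_i$. With $y=(I-W_i)x$,
\[ x^\top(I-W_i^2)x-|B_ix|_i^2=\tfrac12y^\top(I+W_i)y\ge0 . \]
So $|B_ix|_i\le(1+\delta)|x|_{i+1}$. The same holds for $B_i^\top$, and hence the dual norms satisfy $|B_id|^*_{i+1}\le(1+\delta)|d|^*_i$. Moreover $|d|_i\le2|d|_i^*$.

To solve $(I-W_0)x=d_0$, we iterate the map $(x_0,\ldots,x_k)\mapsto(x'_0,\ldots,x'_k)$ given by
\[ d_{i+1}=B_id_i+E_{i+1}x_{i+1},\qquad x'_k=d_k,\qquad x'_i=\tfrac12d_i+B_ix'_{i+1}. \]
By the bounds above, its Lipschitz constant in the norm $\max_i|x_i|_i$ is $O(k^2\delta)\le1/2$. At the fixed point, $(I-W_i)x_i=d_i$ for all $i$. Indeed, this holds for $k$. If it holds for $i+1$, then $(I-W_i^2)x_{i+1}=B_id_i$, and the identity gives it for $i$. So $O(\log P)$ iterations suffice. One iteration consists of $O(k)$ multiplications by sparse matrices of norm $O(1)$. It amplifies rounding errors by at most $2^{O(k)}$, and so fixed point numbers of $O(\log N)$ bits suffice.
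\end{proof}

\end{document}
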